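# Two-dimensional gravity water waves without spatial decay: beyond the $\varepsilon^{-8}$ time scale

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider two-dimensional gravity waves on infinitely deep water, with data of size $\varepsilon$ in an unweighted Sobolev space of high order. We prove that the solution exists, and keeps size $O(\varepsilon)$, up to time $\varepsilon^{-10+\gamma}$ for any $\gamma>0$. The best previous lifespan was $\varepsilon^{-6}$, and the conjectured one was $\varepsilon^{-8}$. If the Fourier transform of the data is also bounded by a positive power of $\varepsilon$, the lifespan exceeds any prescribed power of $1/\varepsilon$. Neither result assumes any rate of spatial decay.

## 1. Introduction

Irrotational gravity waves in the domain $\{y<h(t,x)\}$, $x\in\mathbb R$, satisfy

$$
h_t=G(h)\psi,\qquad \psi_t=-h-\tfrac12\psi_x^2+\tfrac12(1+h_x^2)B^2. \tag{1.1}
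$$

Here $G(h)$ is the Dirichlet–Neumann operator, and

$$
B=B(h)\psi=\frac{G(h)\psi+h_x\psi_x}{1+h_x^2},\qquad V=V(h)\psi=\psi_x-Bh_x .
$$

Let $\Lambda=|D|^{1/2}$ and let $T_fg$ denote the paraproduct. Put

$$
\omega=\psi-T_Bh,\qquad u=h+i\Lambda\psi,\qquad U=h+i\Lambda\omega .
$$

We say that the data have *size $\varepsilon$ in $H^s$* if $u_0\in H^{s-1/2}$ and $\|U_0\|_{H^s}\le\varepsilon$. For small $\varepsilon$ this holds whenever $\|h_0\|_{H^{s+1/2}}+\|\Lambda\psi_0\|_{H^s}\le\varepsilon/2$.

### Previous results

Small data that are also spatially localized give global solutions [IP, AD2, AIT]. Without localization, the known lifespans are as follows.

| Lifespan | Source |
|---|---|
| $\varepsilon^{-2}$ | Wu [W1], Ionescu–Pusateri [IP], Alazard–Delort [AD], Hunter–Ifrim–Tataru [HIT] |
| $\varepsilon^{-3}$ | Wu [W2]; on the circle, Berti–Feola–Pusateri [BFP] |
| $\varepsilon^{-4}$ | Zheng [Z] |
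| $\varepsilon^{-6}$ | Deng–Ionescu–Pusateri [DIP] |

Ifrim and Tataru conjectured that one-dimensional dispersive flows with conservative cubic nonlinearity have lifespan $\varepsilon^{-8}$. They proved this for Schrödinger models and described the time scale as likely optimal [IT2, IT3]. Ifrim, Pineau and Tataru recently obtained global solutions for nonlocalized *three*-dimensional gravity waves [IPT]. They identify the $\varepsilon^{-8}$ conjecture as the relevant statement for (1.1), and defer that problem to later work.

### New results

**Theorem 1.** Let $0<\gamma<1$. For every sufficiently large integer $s$ there are $\varepsilon_0,C_0>0$ with the following property. Data of size $\varepsilon\le\varepsilon_0$ in $H^s$ generate a unique solution of (1.1), with $U$ continuous in $H^s$, and

$$
\|U(t)\|_{H^s}\le C_0\varepsilon\qquad\text{for }|t|\le\varepsilon^{-10+\gamma}.
$$

On this interval the energy spectrum is frozen to leading order: for each real $\alpha\in C_c^\infty(\mathbb R\setminus\{0\})$,

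$$
\Big|\int\alpha(\xi)\big(|\hat U(t,\xi)|^2-|\hat U(0,\xi)|^2\big)\,d\xi\Big|\le C_\alpha\,\varepsilon^{2+\gamma/2}. \tag{1.2}
$$

At high regularity, this proves the conjectured lifespan and uniform bound for water waves. It also shows that $\varepsilon^{-8}$ is not the limiting time scale for this equation.

**Theorem 2.** Let $0<\gamma<1$ and $N\ge1$. For every sufficiently large integer $s$ there are $\varepsilon_0,C_0>0$ with the following property. Suppose that the data have size $\varepsilon\le\varepsilon_0$ in $H^s$ and that $\|\hat u_0\|_{L^\infty}\le\varepsilon^\gamma$. Then the solution exists and satisfies $\|U(t)\|_{H^s}\le C_0\varepsilon$ for $|t|\le\varepsilon^{-N}$.

The extra hypothesis involves only $|\hat u_0|$. For example, it allows $\hat u_0=\varepsilon e^{i\vartheta(\xi)}\phi(\xi)$ with $\phi\in C_c^\infty$ and an arbitrary measurable phase $\vartheta$.

We do not claim that the exponent $10$ is optimal. Global existence for general small Sobolev data remains open.

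### Ideas of the proof

The scale $\varepsilon^{-8}$ comes from envelope solitons. A soliton of $L^2$ norm $\varepsilon$ has amplitude and frequency width $\varepsilon^2$, so $\int|u|^6dx\sim\varepsilon^{10}$. A general sextic energy flux therefore reaches size $\varepsilon^2$ at time $\varepsilon^{-8}$. For water waves, reversibility makes the sextic flux vanish when all frequencies coincide, which gains a factor $\varepsilon^2$. The quartic and quintic fluxes gain the same factor from a second, sharper bilinear estimate.

We carry this out for frequencies up to a small power of $1/\varepsilon$, where losing derivatives is harmless. Higher frequencies travel slowly. For them it suffices to integrate $|u|^2$ along slow curves.

Several tools come from earlier work:

- Corrected density–flux identities and the division lemma follow Ifrim–Tataru [IT1, IT2]. For the interaction Morawetz identity see also Planchon–Vega [PV].
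- The quadratic normal form is classical; see Craig–Sulem [CS] and [HIT].
- The use of momentum density for local energy decay is due to Alazard–Ifrim–Tataru [AlIT].
- Section 6 combines a change of coordinates in the spirit of Wu [W1] with Alinhac's ghost weight [Al].
- Section 7 is related to Grünrock's Fourier–Lebesgue theory [Gr].

## 2. Reduction to bounded frequencies

### 2.1. Quoted results

Let $s$ be a large integer and let $\|U\|_{H^s}$ be small. We use the following facts.

**(A)** [AD, §1.2] Small data give a unique solution on a time interval of length at least $1$, with $U$ continuous in $H^s$. The energy $\mathcal E=\int (h^2+\psi G(h)\psi)\,dx$ is conserved.

**(B)** [AD, Theorem 2.1.1] For $4\le k\le s$ we have $\|G(h)f\|_{H^{k-1}}\lesssim\|\Lambda f\|_{H^{k-1/2}}$. Consequently $\|u-U\|_{H^{s-1/2}}\lesssim\|U\|_{H^s}^2$.

**(C)** [AD, Theorem 2.1.1 and Introduction, §3] With the Taylor coefficient $a=1+B_t+VB_x$,

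$$
h_t+\partial_xT_Vh-|D|\omega=f_1,\qquad \omega_t+T_V\omega_x+T_ah=f_2, \tag{2.1}
$$

where $\|f_1\|_{H^{2s-10}}+\|f_2\|_{H^{2s-10}}\lesssim1$. Here we take the Hölder index in [AD] to be $s-3/4$.

**(D)** [La] The derivative of $G(h)f$ with respect to $h$, in the direction $\dot h$, is
$$-G(h)(\dot h\,B(h)f)-\partial_x(\dot h\,V(h)f).$$

### 2.2. Parameters and the bootstrap

Put $T=\varepsilon^{-N}$, where $N=10-\gamma$ in Theorem 1. Fix an integer $M\ge2N+10$, and put $L=\varepsilon^{-\theta}$. We choose, in this order, $\theta$ small, $s$ large, $C_0$ large and $\varepsilon$ small.

Constants in $\lesssim$ may depend on every parameter except $\varepsilon$. Constants written $C_s$ are also independent of $C_0$. We write

$$
A\lessapprox A'\quad\text{if}\quad A\lesssim L^CA'\ \text{ with }C\text{ depending only on }M.
$$

It is essential that $C$ does not depend on $s$ or $\theta$. Our choices then ensure that $A\lessapprox\varepsilon^\gamma$ implies $A\le\varepsilon^{\gamma/2}\le L^{-1}$, and that $L^{-s/2}\le\varepsilon^{10M}$.

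Assume that the solution exists on $[0,T_*]$, where $T_*\le T$, and satisfies $\|U\|_{H^s}\le2C_0\varepsilon$. By (A) and time reversal, it suffices to improve this bound to $C_0\varepsilon$. All space-time norms below are taken over $[0,T_*]\times\mathbb R$.

### 2.3. The normal form

Let $\mathcal H=\partial_x|D|^{-1}$, so that $\mathcal H|D|=\partial_x$ and $\mathcal H\partial_x=-|D|$. Define

$$
X=\mathcal Hh,\qquad \tilde h=h+\tfrac12|D|X^2,\qquad \tilde\psi=\psi+\mathcal H(X|D|\psi),\qquad \tilde u=\tilde h+i\Lambda\tilde\psi .
$$

Then $\|\tilde u-U\|_{H^{s-2}}\lesssim\varepsilon^2$. For a set $S$ of indices, write $\xi_S=\sum_{j\in S}\xi_j$.

**Lemma 3.** There is $k=k(M)$ such that

$$
\tilde u_t+i\Lambda\tilde u=i\sum_{n=3}^M\mathcal N_n(\tilde u)+O_{H^{s-k}}(\varepsilon^{M+1}).
$$

Here $\mathcal N_n$ is a sum of $n$-linear Fourier multipliers applied to $\tilde u$ and $\bar{\tilde u}$. Their symbols are real and homogeneous of degree $n-\frac12$.

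Fix the signs of the input frequencies $\xi_j$ and of the output frequency $\xi$. Then each symbol is $|\xi|^{1/2}$ times a polynomial in $|\xi|^{1/2}$, the $|\xi_j|^{1/2}$, and the $|\xi_S|$ with $1<|S|<n$. When $n=3$, each monomial involves at most one such set $S$.

*Proof.* A *tree* is an expression built from the leaves $h,\mathcal Hh,\psi_x,|D|\psi$ using products, $\partial_x$ and $|D|$. Say that a function *has an expansion* if it is a linear combination of trees with at most $M$ leaves, up to an error $O(\varepsilon^{M+1})$ in some $H^{s-k}$ with $k$ independent of $s$.

Apply Taylor's formula to $\tau\mapsto G(\tau h)\psi$, using (B) and (D). This gives an expansion of $G(h)\psi$ in which the outermost operation of each nonlinear tree is $\partial_x$ or $|D|$. It begins with

$$
|D|\psi-\partial_x(h\psi_x)-|D|(h|D|\psi).
$$

In the same way, $G(h)$ preserves the class of functions with expansions. Hence $B$, $V$, $a-1$, the leaves, and their space and time derivatives of any fixed order all have expansions.

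We can rewrite every expansion in terms of $(\tilde h,\tilde\psi)$ by iterating the identities

$$
\begin{aligned}
h&=\tilde h-\tfrac12|D|X^2,& X&=\mathcal H\tilde h-\tfrac12\partial_xX^2,\\
\psi_x&=\tilde\psi_x+|D|(X|D|\psi),& |D|\psi&=|D|\tilde\psi-\partial_x(X|D|\psi).
\end{aligned}
$$

Thus each nonlinear term in $\tilde u_t$ is one of $\partial_x,|D|,\Lambda,\Lambda\mathcal H$ applied to a tree. This gives the stated form of the symbols, since a tree with three leaves has at most one inner product of two leaves. Homogeneity follows from scaling.

With $\phi=|D|\psi$, the quadratic parts of $\tilde h_t-|D|\tilde\psi$ and $\tilde\psi_t+\tilde h$ are, respectively,

$$
-\partial_x(h\mathcal H\phi+\phi\mathcal Hh)-|D|(h\phi-\mathcal Hh\,\mathcal H\phi),\qquad
\tfrac12\big(\phi^2-(\mathcal H\phi)^2\big)+\mathcal H(\phi\mathcal H\phi).
$$

Both vanish by the identity $\mathcal H(fg-\mathcal Hf\,\mathcal Hg)=f\mathcal Hg+g\mathcal Hf$.

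Finally, the equations for $(\tilde h,\tilde\psi)$ are real and commute with $x\mapsto-x$, so their symbols are real. By reversibility, $\tilde h_t$ is odd in $\tilde\psi$ and $\tilde\psi_t$ is even in $\tilde\psi$. Substituting $\Lambda\tilde\psi=(\tilde u-\bar{\tilde u})/2i$ shows that $\tilde u_t$ has purely imaginary symbols. ∎

### 2.4. Truncation

Let $\chi$ be a smooth even cutoff, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. We use $z=p(D)\chi(D/\ell)\tilde u$ for two choices of $(p,\ell)$:

$$
z^\flat:\quad p=1,\ \ \ell=L;\qquad\qquad z^\sharp:\quad p(\xi)=\langle\xi\rangle^s\langle\xi/L^4\rangle^{-s},\ \ \ell=L^5 .
$$

In both cases $\|z\|_{L^2}\lesssim\varepsilon$ and $\|z(0)\|_{L^2}\le2\varepsilon$. Moreover,

$$
z_t+i\Lambda z=i\sum_{n=3}^Mp(D)\chi(D/\ell)\,\mathcal N_n(p(D)^{-1}z)+e,\qquad \|e\|_{L^\infty_tL^2_x}\lessapprox\varepsilon^{M+1}. \tag{2.2}
$$

Indeed, the remainder in Lemma 3 costs at most a factor $L^{5k}$. Truncating the inputs of $\mathcal N_n$ gives an error $\lessapprox L^{-s}$. For $z^\sharp$ this uses $p\le L^{4s}$.

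We have $p(\sum\xi_j)\lesssim\max_j p(\xi_j)$, and every derivative of $p$ is $\lesssim p$. Hence $p(\sum\xi_j)/\prod p(\xi_j)$ and all its derivatives are $\lesssim1$.

Define the *slow-curve norm* and the associated quantity

$$
\|F\|_{\rm sl}=\sup_{|\dot x|\le2/L}\int_0^{T_*}|F(t,x(t))|\,dt,\qquad
\mathcal L=\max_\pm\big\||\Pi_\pm z^\flat|^2\big\|_{\rm sl}.
$$

The supremum is over Lipschitz curves, and $\Pi_\pm$ project onto positive and negative frequencies. Under the hypotheses of either theorem we shall prove

$$
\sup_t\|z^\sharp(t)\|_{L^2}\le C_s\varepsilon,\qquad \mathcal L\lessapprox\varepsilon^\gamma. \tag{2.3}
$$

The first bound gives $\|\chi(D/L^4)U\|_{H^s}\le C_s\varepsilon$. By Proposition 11, the second gives the same bound for $(1-\chi(D/L^4))U$. So (2.3) closes the bootstrap.

## 3. Multilinear forms

Let $z$ be either truncation, and put $v_+=\Pi_+z$ and $v_-=\overline{\Pi_-z}$. We call the four functions $v_\pm,\bar v_\pm$ *waves*. Give $v_\pm$ the sign $\sigma=1$, and $\bar v_\pm$ the sign $\sigma=-1$.

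Let $K$ act as $\pm\Lambda$ on both $v_\pm$ and $\bar v_\pm$, and let $\kappa$ be its symbol. A wave has spatial frequency $\xi=\sigma\kappa^2$, and its linear equation is $f_t=-i\sigma Kf$. Conjugation changes $\sigma$ and preserves $\kappa$. The corresponding frequency of $z$ is $\kappa|\kappa|$.

For waves $f_1,\dots,f_n$ define

$$
[m]=[m](f_1,\dots,f_n)=(2\pi)^{-n}\int e^{ix\sum\xi_j}\,m\prod\hat f_j(\xi_j)\,d\xi,
$$

$$
\Sigma=\sum\sigma_j\kappa_j^2,\qquad \Delta=\sum\sigma_j\kappa_j .
$$

We regard $m$ as a function of either $\xi$ or $\kappa$, on the orthant determined by the waves.

Call $m$ *admissible* if, where all $|\xi_j|\le2L^5$, it agrees with the Fourier transform in $\xi$ of a measure of total mass $\lessapprox1$. Then $[m]$ is a superposition of products of translates of the waves. A *form of degree $n$* is a sum of such expressions. Products of admissible symbols are admissible, and the mass is invariant under dilations.

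Below, "smooth" means that all derivatives up to a sufficiently high order, depending only on $M$, are $\lessapprox1$.

*Every smooth function of the $\kappa_j$ and the $(\xi_S)_\pm^{1/2}$ is admissible.* To see this, cut the function off and expand it in a Fourier integral. This reduces the claim to the one-variable functions $\chi(\xi/R)e^{i\tau\xi_\pm^{1/2}}$ with $1\le R\lessapprox1$. Their $W^{1,3/2}$ norms are $\lessapprox\langle\tau\rangle$, and $W^{1,3/2}(\mathbb R)\subset\mathcal FL^1$.

In particular, trees and the nonlinearities in (2.2) are forms. Hölder's and Bernstein's inequalities give, for $n\ge2$,

$$
\|[m]\|_{L^\infty_tL^1_x}\lessapprox\varepsilon^n,\qquad\text{and, if }z=z^\flat,\qquad \|[m]\|_{\rm sl}\lessapprox\varepsilon^{n-2}\mathcal L. \tag{3.1}
$$

Substituting (2.2) into each slot gives

$$
\partial_x[m]=i[\Sigma m],\qquad \partial_t[m]=-i[\Delta m]+i\sum_{k\ge n+2}[m_k]+O_{L^1_{t,x}}(\varepsilon^4). \tag{3.2}
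$$

The sum is finite, and $[m_k]$ is a form of degree $k$. Its symbols are real if $m$ is real.

Our two basic space-time quantities are

$$
\mathcal D=\sup_{f,g}\|Kf\cdot g-f\cdot Kg\|_{L^2_{t,x}}^2,\qquad \mathcal Z=\max_\pm\|v_\pm\|_{L^6_{t,x}}^6 .
$$

The supremum is over all spatial translates $f,g$ of waves. Both quantities are finite.

A *null factor* on the pair $\{i,j\}$ is either $\kappa_i-\kappa_j$ or, when $\sigma_i=-\sigma_j$, the function $|\xi_i+\xi_j|$. For a null factor $\nu$,

$$
\|[\nu](f,g)\|_{L^2_{t,x}}\lessapprox\mathcal D^{1/2}. \tag{3.3}
$$

For the second type, use $\||D|(fg)\|_2=\|\partial_x(fg)\|_2$ and $\xi_1+\xi_2=\pm(\kappa_1+\kappa_2)(\kappa_1-\kappa_2)$.

**Lemma 4.** We have $\mathcal Z\lessapprox(T\varepsilon^{10})^{1/3}\mathcal D^{2/3}$. Moreover, the following bounds hold for a symbol equal to an admissible symbol times the indicated factors.

| Degree | Factors | $L^1_{t,x}$ norm is $\lessapprox$ |
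|---|---|---|
| $4$ | null factors on two disjoint pairs | $\mathcal D$ |
| $5$ | one null factor | $\mathcal D+\mathcal Z$ |
| $6$ | none | $\mathcal Z$ |
| $6$ | one null factor | $\varepsilon^2\mathcal D$ |
| $\ge7$ | none | $\varepsilon^2(\mathcal D+\mathcal Z)$ |

*Proof.* Let $F=|v_\pm|^2$. Then $\|F\|_{L^1_x}\lesssim\varepsilon^2$, and $\|F_x\|_{L^2_{t,x}}^2\lessapprox\mathcal D$ by (3.3). The Gagliardo–Nirenberg inequalities give

$$
\|F\|_{L^3_x}^3\lesssim\|F\|_{L^1_x}^{5/3}\|F_x\|_{L^2_x}^{4/3},\qquad
\|F\|_{L^4_x}^4\lesssim\|F\|_{L^1_x}^2\|F_x\|_{L^2_x}^2 .
$$

Integrating in time gives the bound for $\mathcal Z$, and also $\|v_\pm\|_{L^8_{t,x}}^8\lessapprox\varepsilon^4\mathcal D$.

Thus a product of three translated waves has $L^2_{t,x}$ norm at most $\mathcal Z^{1/2}$. A product of four has norm $\lessapprox\varepsilon^2\mathcal D^{1/2}$. The table follows from these bounds, (3.3) and Cauchy–Schwarz. ∎

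We also need two algebraic facts.

**Lemma 5.** Let $n\ge4$ and $\kappa\in\mathbb R^n\setminus\{0\}$, and suppose that $\Sigma=\Delta=0$. Then one of the following holds.

1. There are disjoint pairs $\{i,j\}$ and $\{k,l\}$ with $\kappa_i\ne\kappa_j$ and $\kappa_k\ne\kappa_l$.
2. All the $\kappa_j$ are equal and $\sum\sigma_j=0$. We call this the *balanced diagonal*. It requires $n$ even.
3. After relabeling, $\kappa_1=\dots=\kappa_{n-1}\ne0$, $\kappa_n=0$ and $\sum_{j<n}\sigma_j=0$. This requires $n$ odd.

*Proof.* Arrange the coordinates in increasing order. Unless $n-1$ of them are equal, the pairs $\{1,n-1\}$ and $\{2,n\}$ give case 1.

Otherwise, relabel so that the first $n-1$ coordinates equal $\kappa_*$, and put $r=\sum_{j<n}\sigma_j$. From $\Delta=0$ we get $\kappa_n=-\sigma_nr\kappa_*$, so $\kappa_*\neq0$. Then $0=\Sigma=\kappa_*^2\,r(1+\sigma_nr)$. The two roots give cases 3 and 2. ∎

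For the waves $(v,\bar v,v,\bar v)$, write

$$
c^*(\kappa)=c(\kappa_2,\kappa_1,\kappa_4,\kappa_3),\qquad c^\dagger(\kappa)=c(\kappa_3,\kappa_4,\kappa_1,\kappa_2).
$$

If $c$ is real, then $\overline{[c]}=[c^*]$ and $[c]=[c^\dagger]$. So in $\operatorname{Im}[c]$ we may assume that $c^*=-c$ and $c^\dagger=c$.

**Lemma 6.** If $c$ is real and smooth, with $c^*=-c$ and $c^\dagger=c$, then $c=\Sigma c'+\Delta c''$ with $c',c''$ real and smooth.

*Proof.* Use the linear coordinates $\kappa_1$, $d_1=\kappa_1-\kappa_2$, $d_2=\kappa_1-\kappa_4$ and $\Delta$. On $\Delta=0$ the symmetries force $c=0$ when $d_1=0$ or $d_2=0$. By Taylor's formula, $c$ is a smooth combination of $d_1d_2$ and $\Delta$. Finally, $\Sigma=2d_1d_2$ on $\Delta=0$. ∎

In all such divisions we multiply the quotients by a cutoff equal to $1$ on the support of $c$.

## 4. Space-time estimates

In Sections 4 and 5 we take $T=\varepsilon^{-10+\gamma}$.

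Let $v\in\{v_+,v_-\}$ and $f=\varphi(K)v$, where $\varphi$ is real and smooth. Define

$$
\rho_k(f)=[(\kappa_1+\kappa_2)^k](f,\bar f),\qquad k=0,1,2.
$$

For these forms $\Sigma=(\kappa_1+\kappa_2)\Delta$. Linear waves therefore satisfy $\partial_t\rho_{k+1}+\partial_x\rho_k=0$.

**Proposition 7.** For $k=0,1$ there are a quartic form $\mathcal B$ and a sum $\mathcal R$ of quartic and quintic forms such that

$$
\partial_t(\rho_{k+1}+\mathcal B)+\partial_x(\rho_k+\mathcal R)=\mathcal S,\qquad
\|\mathcal S\|_{L^1_{t,x}}\lessapprox\mathcal D+\mathcal Z+\varepsilon^4. \tag{4.1}
$$

If $\tilde\varphi$ is smooth and equals $1$ on $\operatorname{supp}\varphi$, we can arrange that every quartic term of $\mathcal B$ and $\mathcal R$ contains a factor $\tilde\varphi(\kappa_j)$.

*Proof.* By (3.2), $\partial_t\rho_{k+1}+\partial_x\rho_k$ is, up to the allowed error, the imaginary part of a sum of forms with real symbols and degrees $n\ge4$. Lemma 4 handles $n\ge6$. For $n=4,5$ we decompose the symbols into three kinds of terms:

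- multiples of $\Sigma$, which go into $\mathcal R$;
- quartic multiples of $\Delta$, which go into $\mathcal B$ and by (3.2) leave errors of degree at least $6$;
- terms covered by the first two rows of Lemma 4, which go into $\mathcal S$.

Decompose into dyadic shells $|\kappa|\sim\mu$ and rescale each shell to unit size. For $\mu\le1$, the homogeneity in Lemma 3 supplies a factor $\mu^5$ or better. Each division below costs at most $\mu^{-2}$. The resulting admissible bounds can therefore be summed over the shells. On each shell we use a fixed finite partition of unity.

*Degree 5.* At each point, either $\Sigma\ne0$ or some $\kappa_i-\kappa_j\neq0$. We divide by that factor.

*Degree 4, away from the balanced diagonal.* By Lemma 5 we can divide by $\Sigma$, by $\Delta$, or by a product $(\kappa_i-\kappa_j)(\kappa_k-\kappa_l)$ over disjoint pairs.

*Degree 4, near the balanced diagonal.* Use a cutoff symmetric in the four variables. Order the waves as $(v,\bar v,v,\bar v)$, the first three being the inputs of $\mathcal N_3$. The sums $\xi_1+\xi_3$ and $\xi_1+\xi_2+\xi_3$ do not vanish here. By Lemma 3, after exchanging slots $1$ and $3$ in some terms, the source is

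$$
\operatorname{Im}\big[c_0+|\xi_1+\xi_2|\,c_1\big],\qquad c_0,c_1\text{ real and smooth}. \tag{4.2}
$$

Lemma 6 handles $c_0$.

Since $|\xi_1+\xi_2|$ is invariant under $*$, we may assume that $c_1^*=-c_1$. Then $c_1$ vanishes where $\kappa_1=\kappa_2$ and $\kappa_3=\kappa_4$. Hence

$$c_1=\Delta c'+(\kappa_3-\kappa_4)c''.$$

The first term goes into $\mathcal B$. The second, multiplied by $|\xi_1+\xi_2|$, has null factors on two disjoint pairs.

For the last assertion, multiply all the quartic decompositions by $1-\prod_j(1-\tilde\varphi(\kappa_j))$. This function equals $1$ on the support of the source symbol and of its permutations. ∎

**Proposition 8.** We have

$$
\mathcal D+\mathcal Z\lessapprox\varepsilon^\gamma. \tag{4.3}
$$

If $\varphi,\phi$ are real smooth cutoffs whose supports are at distance $\gtrsim1$, then for all translates $f_1,f_2$ of waves,

$$
\|\varphi(K)f_1\cdot\phi(K)f_2\|_{L^2_{t,x}}^2\lessapprox\varepsilon^{2+\gamma}. \tag{4.4}
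$$

*Proof.* Suppose that $\partial_tA_j+\partial_xF_j=S_j$ for $j=1,2$. Differentiating $\iint_{x<y}A_1(x)A_2(y)\,dx\,dy$ in time gives

$$
\Big|\iint(A_1F_2-F_1A_2)\,dx\,dt\Big|\le2\|A_1\|\|A_2\|+\|A_1\|\|S_2\|_{L^1_{t,x}}+\|A_2\|\|S_1\|_{L^1_{t,x}}, \tag{4.5}
$$

where the unmarked norms are $L^\infty_tL^1_x$.

For now let $\varphi,\phi$ be arbitrary real smooth functions. Let $f=\varphi(K)v$, and let $g$ be a translate of $\phi(K)v'$, where $v,v'\in\{v_+,v_-\}$. Apply (4.5) to the identities (4.1), with $k=1$ for $f$ and $k=0$ for $g$. Then exchange $f$ and $g$ and add. The quartic part of the integrand is

$$
\rho_2(f)\rho_0(g)+\rho_0(f)\rho_2(g)-2\rho_1(f)\rho_1(g).
$$

As a form in $(f,\bar f,g,\bar g)$, it has symbol

$$
(\kappa_1+\kappa_2-\kappa_3-\kappa_4)^2=4(\kappa_1-\kappa_4)(\kappa_2-\kappa_3)+\Delta^2 .
$$

The first term gives $4|Kf\cdot\bar g-f\cdot K\bar g|^2$. By (3.2), the second gives a time derivative and forms of degree at least $6$. Therefore

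$$
\|Kf\cdot\bar g-f\cdot K\bar g\|_{L^2_{t,x}}^2\lessapprox\varepsilon^4+\varepsilon^2(\mathcal D+\mathcal Z)+\|\mathcal F_6\|_{L^1_{t,x}}, \tag{4.6}
$$

where $\mathcal F_6$ is a sextic form. All bounds are uniform in the translation.

First take $\varphi=\phi=1$. Pairs of waves with the same sign $\sigma$ are covered by the pointwise identity

$$
|Kf\cdot g-f\cdot Kg|^2=|Kf\cdot\bar g-f\cdot K\bar g|^2-4\operatorname{Im}(\bar fKf)\operatorname{Im}(\bar gKg),
$$

because $2|\operatorname{Im}(\bar fKf)|=|Kf\cdot\bar f-f\cdot K\bar f|$. Lemma 4 now yields

$$
\mathcal D\lessapprox\varepsilon^4+\varepsilon^2\mathcal D+\varepsilon^{\gamma/3}\mathcal D^{2/3}.
$$

This proves (4.3).

Now let $\varphi,\phi$ have separated supports, and choose $\tilde\varphi,\tilde\phi$ with separated supports too. Every term of $\mathcal F_6$ has one variable in $\operatorname{supp}\tilde\varphi$ and another in $\operatorname{supp}\tilde\phi$. For the terms involving $\mathcal B$ or $\mathcal R$, this is the last assertion of Proposition 7. For the terms coming from $\Delta^2$, it holds because (3.2) changes only one of the four slots.

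We may therefore extract a null factor from each term of $\mathcal F_6$. By Lemma 4 and (4.3), the right side of (4.6) is $\lessapprox\varepsilon^{2+\gamma}$. Since $\tilde\varphi(\kappa_1)\tilde\phi(\kappa_2)/(\kappa_1-\kappa_2)$ is admissible, the same bound holds for $\|f\bar g\|_2^2=\|fg\|_2^2$. ∎

**Proposition 9.** $\mathcal L\lessapprox\varepsilon^\gamma$.

*Proof.* Take $z=z^\flat$, $\varphi=1$ and $k=0$ in (4.1), so that $\rho_0=|v|^2$. Integrate over the region $x<x(t)$, where $|\dot x|\le2/L$. This gives

$$
\int_0^{T_*}|v(t,x(t))|^2dt\le2\|\rho_1+\mathcal B\|_{L^\infty_tL^1_x}+\|\mathcal S\|_{L^1_{t,x}}+\|\mathcal R\|_{\rm sl}+\tfrac2L\|\rho_1+\mathcal B\|_{\rm sl}.
$$

On frequencies $|\xi|\le2L$, the operator $K$ has a kernel of $L^1$ norm $\lesssim L^{1/2}$. Hence $\|\rho_1\|_{\rm sl}\lesssim L^{1/2}\mathcal L$. By (3.1) and (4.3),

$$
\mathcal L\lesssim L^C\varepsilon^\gamma+(L^C\varepsilon^2+L^{-1/2})\mathcal L .
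$$

The last term is absorbed. ∎

For linear solutions with spectrum in $[-2L,2L]$, the same argument gives, on any time interval,

$$
\big\||\Pi_\pm e^{-it\Lambda}f|^2\big\|_{\rm sl}\lesssim L^{1/2}\|f\|_{L^2}^2. \tag{4.7}
$$

## 5. Almost conservation of the spectrum

**Proposition 10.** Let $\alpha$ be a fixed real function that is bounded with all its derivatives and vanishes near $0$. Then $\mathcal Q=\langle\alpha(D)z,z\rangle$ satisfies
$$|\mathcal Q(t)-\mathcal Q(0)|\lessapprox\varepsilon^{2+\gamma}.$$

*Proof.* The integral $\int[m]\,dx$ depends only on the restriction of $m$ to $\Sigma=0$.

Call a symbol *regular* if it is a polynomial in the $|\xi_S|$ whose coefficients are real smooth functions of $\kappa$, supported in $|\kappa|\gtrsim1$. By (2.2) and Lemma 3,

$$
\frac{d\mathcal Q}{dt}=\sum_{n=4}^{M+1}\operatorname{Im}\int[m_n]\,dx+O(\varepsilon^M)
$$

with regular symbols $m_n$. Indeed, on $\Sigma=0$ the output factor $|\xi|^{1/2}$ equals $\pm\kappa_n$, where the $n$-th wave is the one paired with the nonlinearity.

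Call a term *acceptable* if its integral over $[0,t]\times\mathbb R$ is $\lessapprox\varepsilon^{2+\gamma}$. Call a pair $\{i,j\}$ *transversal* if $|\kappa_i-\kappa_j|\gtrsim1$ on the support of the symbol. After a partition of unity in $\kappa_i$ and $\kappa_j$ with $\lessapprox1$ pieces, (4.4) applies to such a pair.

The following forms are acceptable:

- **(a)** forms of degree at least $7$, and sextic forms with a null factor, by Lemma 4 and (4.3);
- **(b)** forms with two disjoint transversal pairs, by (4.4);
- **(c)** quintic forms with a transversal pair and a null factor on a disjoint pair, since these are bounded by $\varepsilon^{1+\gamma/2}\cdot\varepsilon^{\gamma/2}\cdot\varepsilon$;
- **(d)** quintic forms $[\Delta m]$ with $m$ admissible, by (3.1), (3.2) and (a).

We use partitions of unity that are homogeneous of degree zero in $\kappa$.

**Degree 4.** Away from the balanced diagonal, Lemma 5 shows that each piece vanishes on $\Sigma=0$, or has type (b), or is $\Delta$ times a regular symbol.

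Near the balanced diagonal the term has the form (4.2). On $\Sigma=0$ we have $|\xi_1+\xi_2|=|\xi_3+\xi_4|$, so this factor is invariant under both $*$ and $\dagger$. Lemma 6 therefore applies to both $c_0$ and $c_1$.

Up to acceptable terms, the quartic contribution is thus $\operatorname{Im}\int[\Delta\beta]\,dx$ with $\beta$ regular. By (3.2), this equals $\frac d{dt}\operatorname{Re}\int[\beta]\,dx$, plus the imaginary part of a sextic integral with real symbol, plus acceptable terms. The boundary terms are $\lessapprox\varepsilon^4$. We add the new sextic symbol to $m_6$.

**Degree 6.** The resulting symbol is real, admissible, and supported in $|\kappa|\gtrsim1$. Away from the diagonal we can extract a null factor, which gives type (a). Near an unbalanced diagonal we have $\Sigma\neq0$.

Near the balanced diagonal, sums of three frequencies do not vanish, so the symbol is regular there. The only proper sums $\xi_S$ that vanish on this diagonal come from pairs with opposite signs and from their complements. On $\Sigma=0$, a set and its complement give the same $|\xi_S|$.

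By Taylor's formula, the symbol is therefore $c(\kappa_{\rm av})$ plus terms with a null factor. Here $c$ is real and $\kappa_{\rm av}=\frac16\sum\kappa_j$. Choose the cutoff near the diagonal to be real and symmetric. Then the term $c(\kappa_{\rm av})$ gives a real-valued form in $(v,\bar v,v,\bar v,v,\bar v)$, and its imaginary part is zero. The remaining terms have type (a).

**Degree 5.** Write the whole quintic contribution as $\int[F]\,dx$, with $F$ symmetrized over permutations of the five slots together with their wave types. By Lemma 5, (b) and (d), we need only consider a conic neighborhood of a ray

$$
\kappa_1=\dots=\kappa_4\neq0,\qquad\kappa_5=0,\qquad\sigma_1+\dots+\sigma_4=0. \tag{5.1}
$$

*We claim that $F$ vanishes on this ray.* Write the symmetrized symbol of $2\operatorname{Re}\langle i\mathcal N_4(\tilde u),\tilde u\rangle$ as $\sum_{j=1}^5n_j$. Here $n_j$ collects the terms in which the $j$-th wave is paired with $\mathcal N_4$. By Lemma 3, $n_j$ is continuous on the closed orthant and vanishes when $\kappa_j=0$. By (2.2),

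$$
F=\frac{\sum_jw(\kappa_j|\kappa_j|)\,n_j}{\prod_jp(\xi_j)},\qquad w(\xi)=\alpha(\xi)p(\xi)^2\chi(\xi/\ell).
$$

On (5.1) we have $n_5=0$, and the other four weights coincide. So $F$ is a multiple of $\sum_j n_j$ there.

Now expand the conserved energy as in Lemma 3:

$$
\mathcal E=\|\tilde u\|_{L^2}^2+\mathcal E_3+\mathcal E_4+\mathcal E_5+\cdots .
$$

The symmetrized symbols $E_n$ of these terms are locally bounded, because in $\int\psi G(h)\psi$ the outer derivative of each tree can be moved onto $\psi$.

The identity $d\mathcal E/dt=0$ holds for all small smooth data. It therefore holds in each degree and, by polarization, for the symmetrized symbols on $\Sigma=0$. Since there is no quadratic nonlinearity, degree three gives $\Delta E_3=0$, and hence $\mathcal E_3=0$. Degree five then gives

$$\sum_jn_j=i\Delta E_5.$$

As $\Delta=0$ on (5.1), the claim follows by continuity.

Near the ray, replace each set $S$ containing $5$ by its complement. Then $F$ is a smooth function $c(\kappa)$ plus terms with a factor $|\xi_i+\xi_j|$, where $i,j\le4$ and $\sigma_i=-\sigma_j$. By the claim, $c$ vanishes on the ray.

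The line containing the ray is defined by the four independent linear forms $\kappa_2-\kappa_1$, $\kappa_3-\kappa_1$, $\kappa_4-\kappa_1$ and $\Delta$. So $c$ is a smooth combination of these forms. The multiple of $\Delta$ has type (d). Every other term has a null factor on a pair $\{i,j\}\subset\{1,\dots,4\}$. A third index $k\le4$ forms a transversal pair with $5$, so these terms have type (c). ∎

Take $z=z^\sharp$ and $\alpha=(1-\chi)^2$. Proposition 10 gives $\|(1-\chi(D))z^\sharp\|_{L^2}\le3\varepsilon$. Conservation of energy gives $\|\chi(D)z^\sharp\|_{L^2}\le C_s\varepsilon$. Together with Proposition 9, this proves (2.3) in the setting of Theorem 1.

Taking $z=z^\flat$ and using $\|z^\flat-U\|_{L^2}\lesssim\varepsilon^2$ gives (1.2).

## 6. High frequencies

In this section $N$ is arbitrary.

**Proposition 11.** If $\mathcal L\lessapprox\varepsilon^\gamma$, then $\|(1-\chi(D/L^4))U\|_{H^s}\le C_s\varepsilon$ on $[0,T_*]$.

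*Proof.* **Step 1: coordinates with quadratic coefficients.** Put

$$Y(t,x)=x-X(t,x),\qquad J=Y_x=1+|D|h,\qquad \mathcal Cf=f\circ Y^{-1}.$$

Define

$$
b=\mathcal C(JV-X_t),\qquad A=\mathcal C(Ja),\qquad D_t=\partial_t+b\partial_y .
$$

Then $D_t\mathcal C=\mathcal C(\partial_t+V\partial_x)$ and $\partial_y\mathcal C=\mathcal CJ^{-1}\partial_x$. The functions $J-1$, $b$ and $A-1$ are $O(\varepsilon)$ in $C^{s-5}$.

The linear parts of $V$ and $X_t$ both equal $\psi_x$. The linear part of $a-1$ is $-|D|h$. Hence the expansions of $JV-X_t$ and $Ja-1$, and of their derivatives, have no linear term. Set

$$
F=|b_y|+|b_{yy}|+|A_y|+|A_{yy}|+|D_tA|+|\partial_yD_tA| .
$$

In the variable $x$, each of these six functions is a sum of forms of degree at least two in the waves of $z^\flat$, up to an error $O(\varepsilon^M)$ in $L^\infty$. A curve with $|\dot y|\le1/L$ corresponds to a curve with $|\dot x|\le2/L$. By (3.1) and the hypothesis,

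$$
\int_0^{T_*}F(t,y(t))\,dt\le L^{-1}\qquad\text{whenever }|\dot y|\le1/L. \tag{6.1}
$$

**Step 2: the weight.** Define

$$
q_0(t,y)=\sup\Big\{L\int_0^tF(\tau,y(\tau))\,d\tau:\ y(t)=y,\ |\dot y|\le1/L\Big\}.
$$

By (6.1), $0\le q_0\le1$. Since $F$ and its Lipschitz constant in $y$ are at most $1$, the function $q_0$ is Lipschitz in $(t,y)$ with constant $\lesssim LT$. Extending curves with velocity $\pm1/L$ shows that

$$
\partial_tq_0\ge L^{-1}|\partial_yq_0|+LF\qquad\text{almost everywhere}.
$$

Let $\Gamma(y)=\pi^{-1}\langle y\rangle^{-2}$, and set $q=\Gamma*q_0+t/T$ and $g=q_t$. Then

$$
0\le q\le2,\quad 0<g\lesssim LT,\quad |q_y|\le\min(1,Lg),\quad |b_y|+|A_y|+|D_tA|\lesssim L^{-1}g. \tag{6.2}
$$

The last bound uses $|f|\lesssim\Gamma*(|f|+|f_y|)$.

Each weight $w\in\{g,e^{-q},ge^{-q}\}$ satisfies $|w_y|\le2w$ and $w(y)\le C\langle y-y'\rangle^2w(y')$. Suppose that $\hat\zeta$ is supported in $[\lambda/2,2\lambda]$, with $\lambda$ large. Then, with absolute constants,

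$$
\int w|\zeta_y|^2\le C\lambda^2\int w|\zeta|^2,\qquad \int w\operatorname{Im}(\bar\zeta\zeta_y)\approx\lambda\int w|\zeta|^2. \tag{6.3}
$$

The upper bounds follow from Schur's test. For the lower bound, write $-i\zeta_y=\frac\lambda4\zeta+\lambda\phi(D/\lambda)\zeta$ with $0\le\phi\in C_c^\infty$. Schur's test shows that $[w^{1/2},\phi(D/\lambda)]w^{-1/2}$ has norm $O(1/\lambda)$ on $L^2$, and the bound follows.

**Step 3: dyadic equations.** Let $P_\lambda$ be a dyadic partition of the positive frequencies, with symbols supported in $[\lambda/2,2\lambda]$. Let $\tilde P_\lambda$ have symbol equal to $1$ on $[\lambda/100,100\lambda]$ and supported in $[\lambda/200,200\lambda]$. Write $\mu\sim\lambda$ for $\lambda/4\le\mu\le4\lambda$. Set

$$
\eta^\lambda=\mathcal C(J^{-1}\tilde P_\lambda h),\quad \zeta^\lambda=\mathcal C\tilde P_\lambda\omega,\qquad
\eta_\lambda=P_\lambda\eta^\lambda,\quad\zeta_\lambda=P_\lambda\zeta^\lambda .
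$$

Call an error *negligible* if it is $O(\lambda^{-5s/4})$ in $H^1$.

Suppose that one of $\hat f_1,\hat f_2$ is supported in $[\lambda/2,2\lambda]$ and the other vanishes on $[\lambda/4,4\lambda]$. Then

$$
\Big|\int J^jf_1\,\overline{f_2\circ Y}\,dx\Big|\lesssim\lambda^{-s/2}\|f_1\|_2\|f_2\|_2,\qquad j=0,1. \tag{6.4}
$$

This is nonstationary phase. After a dyadic decomposition, the derivative of the phase $\xi x-\xi'Y(x)$ is comparable to the larger frequency. Integrate by parts $s-10$ times in $x$ in the operator kernel, and apply Schur's test.

In particular, for $\mu\sim\lambda$, the differences $P_\mu\eta^\lambda-\eta_\mu$ and $P_\mu\zeta^\lambda-\zeta_\mu$ are negligible.

Apply $\tilde P_\lambda$ to (2.1). On positive frequencies $|D|=-i\partial_x$. Paraproducts acting on $\tilde P_\lambda h$ and $\tilde P_\lambda\omega$ can be replaced by products. The error is negligible, because it involves only frequencies $\gtrsim\lambda$ of the coefficients.

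The commutators of $\tilde P_\lambda$ with the paraproducts have no spectrum in $[\lambda/4,4\lambda]$. By (6.4), they become negligible after we change variables and apply $P_\lambda$. We obtain

$$
\partial_t\eta_\lambda+\partial_y(b\eta_\lambda)+i\partial_y\zeta_\lambda=F_1,\qquad D_t\zeta_\lambda+A\eta_\lambda=F_2, \tag{6.5}
$$

where, up to negligible errors,

$$
F_1=-\sum_{\mu\sim\lambda}\partial_y[P_\lambda,b]\eta_\mu,\qquad
F_2=-\sum_{\mu\sim\lambda}\big([P_\lambda,b]\partial_y\zeta_\mu+[P_\lambda,A]\eta_\mu\big).
$$

The other frequencies of $\eta^\lambda,\zeta^\lambda$ contribute negligibly, because they meet only frequencies $\gtrsim\lambda$ of $b$ and $A$.

For $c\in\{b,A\}$, the kernel formula for the commutator and (6.2) give

$$
\lambda\big|[P_\lambda,c]f\big|(y)+\big|\partial_y[P_\lambda,c]f\big|(y)\lesssim\frac{g(y)}L\int\frac{\lambda|f(y')|}{\langle\lambda(y-y')\rangle^4}\,dy'. \tag{6.6}
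$$

**Step 4: weighted energy.** Put $e_\lambda=A|\eta_\lambda|^2+\operatorname{Im}(\bar\zeta_\lambda\partial_y\zeta_\lambda)$. A direct computation from (6.5) gives

$$
\begin{aligned}
\partial_te_\lambda+\partial_y\big(be_\lambda+A\operatorname{Im}(\bar\zeta_\lambda\eta_\lambda)\big)
={}&(D_tA-b_yA)|\eta_\lambda|^2+2A\operatorname{Re}(\bar\eta_\lambda F_1)\\
&+\operatorname{Im}(\bar F_2\,\partial_y\zeta_\lambda+\bar\zeta_\lambda\,\partial_yF_2).
\end{aligned} \tag{6.7}
$$

Define

$$
E_\lambda=\int e^{-q}e_\lambda\,dy,\qquad \mathcal G_\lambda=\int g\,(|\eta_\lambda|^2+\lambda|\zeta_\lambda|^2)\,dy .
$$

By (6.3), $E_\lambda\approx\|\eta_\lambda\|_2^2+\lambda\|\zeta_\lambda\|_2^2$.

Let $\lambda\ge L^3$. Multiply (6.7) by $e^{-q}$ and integrate in $y$. There are three contributions to $dE_\lambda/dt$.

- The time derivative of the weight contributes at most $-c\,\mathcal G_\lambda$, with $c>0$, by (6.3).
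- Since $|q_y|\le Lg$, the flux contributes $\lesssim L(\varepsilon+\lambda^{-1/2})\mathcal G_\lambda\lesssim L^{-1/2}\mathcal G_\lambda$.
- The right side of (6.7) is estimated by (6.2), (6.3) and (6.6).

Altogether,

$$
\frac{dE_\lambda}{dt}+c\,\mathcal G_\lambda\lesssim L^{-1/2}\sum_{\mu\sim\lambda}\mathcal G_\mu+\lambda^{1-9s/4}.
$$

Multiply by $d_\lambda=\lambda^{2s}\min(1,\lambda/L^4)^{2s}$, integrate in time, and sum over $\lambda\ge L^3$. The sums converge by the bootstrap assumption and the boundedness of $g$.

Neighboring weights $d_\mu$ are comparable, so the terms $\mathcal G_\mu$ with $\mu\ge L^3$ are absorbed. For the remaining $\mu$ we have $d_\mu\le L^{-2s}\mu^{2s}$, so they contribute $\lesssim L^{1-2s}T^2$. The last term contributes $\lesssim TL^{3-3s/4}$. Both contributions are at most $\varepsilon^2$. Hence

$$
\sum_{\lambda\ge L^3}d_\lambda E_\lambda(t)\le C_s\varepsilon^2 .
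$$

Finally, $P_\lambda h=P_\lambda(J\,\eta^\lambda\circ Y)$ and $P_\lambda\omega=P_\lambda(\zeta^\lambda\circ Y)$. So (6.4) gives

$$
\|P_\lambda h\|_2^2+\lambda\|P_\lambda\omega\|_2^2\le C\sum_{\mu\sim\lambda}E_\mu+O(\lambda^{1-5s/2}).
$$

Multiply by $\lambda^{2s}$ and sum over $\lambda\ge L^4/2$. Since $h$ and $\omega$ are real, their positive frequencies control their norms. ∎

This completes the proof of Theorem 1.

## 7. Proof of Theorem 2

It remains to prove (2.3) when $T=\varepsilon^{-N}$ and $\|\hat u_0\|_\infty\le\varepsilon^\gamma$. In this section all input and output frequencies lie in $[-2L^5,2L^5]$.

For $r\in\{2,\infty\}$, let $\mathcal X_r$ consist of the functions on $[0,T_*]\times\mathbb R$ that can be written as

$$
\hat f(t,\xi)=\int e^{it(\tau-|\xi|^{1/2})}g(\tau,\xi)\,d\tau,\qquad\text{with norm}\quad \|f\|_{\mathcal X_r}=\inf_g\int\|g(\tau,\cdot)\|_{L^r}\,d\tau .
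$$

Then $\|f\|_{L^\infty_tL^2_x}\le C\|f\|_{\mathcal X_2}\lessapprox\|f\|_{\mathcal X_\infty}$. Inserting the cutoff $\chi(t/T)$ shows that $\|e^{-it\Lambda}f_0\|_{\mathcal X_r}\le C\|\hat f_0\|_{L^r}$.

Let $\mathcal IF=\int_0^te^{-i(t-t')\Lambda}F(t')\,dt'$. We have the crude bound

$$
\|\mathcal IF\|_{\mathcal X_2}\lesssim T\|F\|_{L^\infty_tL^2_x}. \tag{7.1}
$$

To see this, extend $F$ by zero, and apply $\|\hat k\|_{L^1_\tau}\lesssim\|k\|_{L^2_t}^{1/2}\|k_t\|_{L^2_t}^{1/2}$ to the $L^2_x$-valued function $k=\chi(t/T)e^{it\Lambda}\mathcal IF$.

**Lemma 12.** Let $\mathcal M$ be an $n$-linear multiplier, $3\le n\le M$, with symbol $|m|\lessapprox1$. Some inputs may be conjugated. Then, for $r\in\{2,\infty\}$,

$$
\|\mathcal I\mathcal M(f_1,\dots,f_n)\|_{\mathcal X_r}\lessapprox\|f_1\|_{\mathcal X_r}\prod_{j\ge2}\|f_j\|_{\mathcal X_\infty}.
$$

*Proof.* We first show that, uniformly in $\xi_0$, $c$ and the signs,

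$$
\Big|\Big\{(\xi_1,\xi_2):\ \xi_1+\xi_2+\xi_3=\xi_0,\ \ \Big|\sum_{j=1}^3\pm|\xi_j|^{1/2}-c\Big|\le\frac1T\Big\}\Big|\lessapprox\frac1T. \tag{7.2}
$$

Write $\xi_j=\sigma_j\kappa_j^2$, choosing the sign of $\kappa_j$ so that $\pm|\xi_j|^{1/2}=\sigma_j\kappa_j$. The Jacobian is $\lessapprox1$. So it suffices to bound

$$\int_{|\Delta-c|\le1/T,\ |\kappa|\le L^3}\delta(\Sigma-\xi_0)\,d\kappa.$$

Put $\sigma_*=\sigma_1+\sigma_2+\sigma_3$, which is nonzero. On the plane $\Delta=d$, write $\kappa=(d/\sigma_*)(1,1,1)+\kappa'$. Then

$$\Sigma=d^2/\sigma_*+\sum\sigma_j\kappa_j'^2.$$

The last sum is a nondegenerate quadratic form on the plane $\sum\sigma_j\kappa'_j=0$, because $\sigma_*\ne0$. The integral over this plane is therefore $\lesssim\log L+\big|\log|\xi_0-d^2/\sigma_*|\big|$. Integrating in $d$ gives $O(T^{-1}\log(TL))$. Since $\log(TL)\lesssim L$, this proves (7.2).

By Minkowski's inequality we may take $\hat f_j=e^{it(\tau_j-|\xi|^{1/2})}g_j(\xi)$, and seek a bound by $\|g_1\|_r\prod_{j\ge2}\|g_j\|_\infty$. Up to conjugations and reflections of the $g_j$, the Fourier transform of $e^{it\Lambda}\mathcal I\mathcal M$ is

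$$
\int_{\sum\xi_j=\xi}m\,\frac{e^{it\Phi}-1}{i\Phi}\prod g_j(\xi_j),\qquad \Phi=\text{const}+|\xi|^{1/2}+\sum\pm|\xi_j|^{1/2}.
$$

Split the domain into the slabs $k\le T\Phi<k+1$. The integer $k$ takes $\lessapprox T$ consecutive values. On the $k$-th slab, the time Fourier transform of $\chi(t/T)(e^{it\Phi}-1)/\Phi$ is bounded by

$$
CT^2\langle k\rangle^{-1}\big(\langle T\tau\rangle^{-2}+\langle T\tau-k\rangle^{-2}\big).
$$

This function has $L^1_\tau$ norm $\lesssim T/\langle k\rangle$.

By (7.2), the slab has measure $\lessapprox1/T$ when $\xi$ is fixed, and also when $\xi_1$ is fixed. Hence the integral of $\prod|g_j|$ over the slab has $L^r_\xi$ norm

$$\lessapprox T^{-1}\|g_1\|_r\prod_{j\ge2}\|g_j\|_\infty.$$

For $r=2$ this is Schur's test. Summing $\langle k\rangle^{-1}$ costs only a logarithm. ∎

Equip $\mathcal X_2$ with the equivalent norm

$$
\|f\|_{\mathcal Y}=\inf_{f=f'+f''}\big(\|f'\|_{\mathcal X_\infty}+T\|f''\|_{\mathcal X_2}\big).
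$$

Then

$$
\|\mathcal I\mathcal M\|_{\mathcal X_2}\lessapprox\|f_1\|_{\mathcal X_2}\prod_{j\ge2}\|f_j\|_{\mathcal Y},\qquad
\|\mathcal I\mathcal M\|_{\mathcal Y}\lessapprox\prod_{j\ge1}\|f_j\|_{\mathcal Y}. \tag{7.3}
$$

For the first bound, decompose $f_2,\dots,f_n$. The term containing only the $f_j'$ is covered by Lemma 12. Every other term gains a factor $1/T$, and is covered by (7.1) and the bound $\|\mathcal M\|_{L^2_x}\lessapprox\prod\|f_j\|_{L^2_x}$.

For the second bound, decompose all the inputs. Use Lemma 12 with $r=\infty$ on the term containing only the $f_j'$, and the first bound on the other terms.

Now let $w=p(D)^{-1}z^\sharp=\chi(D/L^5)\tilde u$. By (2.2),

$$
w=e^{-it\Lambda}w(0)+\mathcal Ip(D)^{-1}e+i\sum_{n=3}^M\mathcal I\chi(D/L^5)\mathcal N_n(w). \tag{7.4}
$$

The difference $\tilde u-u$ consists of multipliers applied to products of two $L^2$ functions of size $O(\varepsilon)$. Hence $\|\hat w(0)\|_\infty\le2\varepsilon^\gamma$. The term containing $e$ has $\mathcal Y$ norm $\lessapprox T^2\varepsilon^{M+1}$.

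Regard $e$ as given. By (7.3), the right side of (7.4) is a contraction on a ball of radius $C\varepsilon^\gamma$ in $\mathcal Y$. Equation (7.4) is also a locally Lipschitz ordinary differential equation in the space of band-limited $L^2$ functions. Its solution is therefore unique, and $\|w\|_{\mathcal Y}\lesssim\varepsilon^\gamma$. In particular $z^\sharp\in\mathcal X_2$.

Since $p(\sum\xi_j)\lesssim\sum p(\xi_j)$, the expression $p(D)\chi(D/L^5)\mathcal N_n(w)$ is a sum of multipliers with symbols $\lessapprox1$. Each has one input $z^\sharp$ and $n-1$ inputs $w$. Applying $p(D)$ to (7.4) and using (7.3) gives

$$
\|z^\sharp\|_{\mathcal X_2}\le C\varepsilon+\varepsilon^{\gamma}\|z^\sharp\|_{\mathcal X_2}.
$$

Thus $\|z^\sharp\|_{\mathcal X_2}\le2C\varepsilon$, which implies the first bound in (2.3).

Finally, $z^\flat=\chi(D/L)w$ is a superposition of linear solutions multiplied by factors $e^{it\tau}$. By (4.7) and Minkowski's inequality,

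$$\mathcal L\lesssim L^{1/2}\|w\|_{\mathcal X_2}^2\lessapprox\varepsilon^2.$$

This proves (2.3), and with it Theorem 2. ∎
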